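\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{notat}[theorem]{Notation}
\newtheorem{hyp}[theorem]{Hypothesis}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\Kv}{K^{\mathrm{vir}}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Higher Fano manifolds are covered by rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


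\begin{abstract}
A Fano manifold whose first $k$ Chern characters are positive is shown
to be covered by $k$-dimensional rational varieties, and for $k\geq 3$
by birational images of $\PP^k$.  Earlier theorems of this kind assume
a lower bound on the degree of minimal rational curves.  No such bound
is assumed here.
\end{abstract}

\maketitle

\section{Statement of results}

\noindent
Let $X$ be a complex Fano manifold of dimension $n$.  It is called
\emph{$k$-Fano} if $\ch_j(T_X)\cdot Z>0$ for every $1\leq j\leq k$ and
every $j$-dimensional subvariety $Z$; this is the condition
$\mathfrak{F}_k$ of~\cite{HFM}.  By Mori's theorem every Fano manifold
is covered by rational curves.  It is expected that every $k$-Fano
manifold of dimension $n\geq k$ is covered by rational varieties of
dimension $k$, cf.~\cite[Abstract and Problem 1.1]{HFM}.  The main
result, Theorem~\ref{thm-main}, proves this for every $k$.  For
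$k\geq 3$ it gives more: a general point of $X$ lies in the image of a
morphism $\PP^k\rightarrow X$ that is birational onto its image.  The
companion question in~\cite{HFM}, on sections of families of $k$-Fano
manifolds, is not addressed.

\medskip\noindent
Let $H$ be a variety of minimal rational curves through a general
point of $X$.  The subvarieties are obtained by passing from $X$ to
$H$, then to a variety of minimal rational curves on $H$, and so on.
This process can stop too early if it reaches a projective space, and
most of the paper concerns that possibility.  Theorem~\ref{thm-linear}
shows that a $2$-Fano manifold for which $H$ is a linear space is
itself a projective space.  There is no hypothesis on the Picard
number.  Propositions~\ref{prop-cubic} and~\ref{prop-ver} show that in
the other cases where $H$ is a projective space, $\ch_3(T_X)$ is
negative on some threefold.  The subvarieties that detect this pass
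through special points of $X$, where minimal rational curves may break
or become obstructed.  These degenerations are controlled by an
inequality on ruled surfaces, Section~\ref{sec-ruled}, and by the
virtual canonical class of the space of stable maps,
Section~\ref{sec-vir}.  The induction is carried out in
Section~\ref{sec-main}.

\medskip\noindent
The statement was known under lower bounds on $p=\dim H$.  De Jong and
Starr produced rational surfaces when the pseudoindex is at least $3$,
\cite{dJS07}.  Araujo and Castravet produced rational surfaces when
$p\geq 1$ and rational threefolds when $p\geq 2$, \cite{AC12}.  Suzuki
and Nagaoka produced rational $k$-folds when $p\geq k^2-k-1$,
\cite{Suzuki}, \cite{Nagaoka}.  Several of these results require only
that the Chern characters be nef.  The iteration of minimal families,
and the recursion behind Lemma~\ref{lem-iter}, are due to Suzuki and
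Nagaoka.  The formula for the virtual canonical class comes
from~\cite{dJS06}.  Other borrowed arguments are credited where they
occur.

\section{Minimal families of rational curves} \label{sec-min}

\noindent
This section collects known results.  Throughout, $X$ is a Fano
manifold of dimension $n$, and $A$ is an ample divisor on $X$.
Projective bundles parametrize lines.

\begin{notat}
For a curve class $\beta$, denote by $\Mb$ the stack
$\Mb_{0,1}(X,\beta)$ of $1$-pointed, genus $0$ stable maps.  For any
family of such maps denote by $\pi$ the projection, by $\sigma$ the
section and by $u$ the map to $X$.  Put $\ev=u\circ\sigma$ and
$\psi=c_1(\sigma^*\omega_\pi)$.  For a class $\alpha$ on $X$ put
$\TT(\alpha)=\pi_*u^*\alpha$.  Finally put,
$$
\theta=\TT(\ch_2(T_X)),\qquad e=-K_X\cdot\beta,\qquad p=e-2,\qquad
q=n-p-1.
$$
\end{notat}

\begin{defn}
A \emph{minimal family} is an irreducible component $U$ of $\Mb$
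dominating $X$ such that, for general $x\in X$, every point of the
fiber $U_x$ is a map from $\PP^1$ that is birational onto its image.
Denote by $H$ a connected component of $U_x$, and by $L$ the
restriction of $\psi$ to $H$.
\end{defn}

\medskip\noindent
A dominating family of least degree is minimal, so minimal families
exist.  The maps in $U_x$ are free, so $H$ is smooth and projective of
dimension $p$.  Because $U$ is irreducible, the various pairs $(H,L)$
are deformations of one another.

\medskip\noindent
A map $f:\PP^1\rightarrow X$ is \emph{standard} if
$f^*T_X\cong\OO(2)\oplus\OO(1)^{p}\oplus\OO^{q}$.  In this case denote
by $T^+$ the subbundle $\OO(2)\oplus\OO(1)^p$.  A standard map is
unramified, hence birational onto its image.  The following facts hold
for every minimal family.
\begin{enumerate}
\item[(F1)] A general member of $U$ is standard,
\cite[IV.2.9]{Kollar}.
\item[(F2)] Every member of $H$ is immersed at $x$, and only finitely
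many have image singular at $x$.  The tangent direction at the marked
point defines a finite morphism $\tau:H\rightarrow\PP(T_xX)$ with
$\tau^*\OO(1)=L$, \cite[Theorems 3.3, 3.4]{Kebekus}.  It is birational
onto its image, \cite{HM}.
\item[(F3)] On any fiber of $\ev$, the tangent map is an immersion at
a standard member.  The affine tangent space of this branch is the
fiber of $T^+$ at the marked point, cf.~\cite{Araujo}.
\item[(F4)] The degree $e$ is at most $n+1$, with equality only if
$X\cong\PP^n$, \cite{CMSB}.
\end{enumerate}

\medskip\noindent
The next formula is \cite[Proposition 1.3]{AC12}.  The proof is
included because the marked point will be allowed to move.

\begin{lem} \label{lem-ch}
On the open substack of $\Mb$ of free maps from $\PP^1$,
$$
\ch(T_{\ev})=\TT(\ch(T_X))\frac{\psi}{1-\exp(-\psi)}-1-\exp(\psi).
$$
In particular $c_1(T_{\ev})=\theta+\frac{p}{2}\psi$.
\end{lem}

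\begin{proof}
Here $\pi$ is a $\PP^1$-bundle.  Thus $\sigma(\sigma+\psi)=0$,
$c_1(T_\pi)=2\sigma+\psi$, and for every class $\alpha$ on $X$,
\begin{equation} \label{eq-dec}
u^*\alpha=\pi^*\ev^*\alpha+(\sigma+\psi)\,\pi^*\TT(\alpha).
\end{equation}
The bundle $T_{\ev}$ is the quotient of $\pi_*(u^*T_X(-\sigma))$ by
$\pi_*(T_\pi(-\sigma))$.  The latter has Chern character
$1+\exp(\psi)$.  For the former, apply Grothendieck-Riemann-Roch
to~\eqref{eq-dec}.  The first summand contributes nothing because
$R\pi_*\OO(-\sigma)=0$.  In the second, $\sigma$ may be set to $0$ in
the Todd class and in $\exp(-\sigma)$.
\end{proof}

\begin{lem} \label{lem-cone}
Let $\PP^s\rightarrow H$ be a morphism pulling back $L$ to $\OO(1)$.
There is a finite morphism $\PP^{s+1}\rightarrow X$ sending a point
$o$ to $x$ and the lines through $o$ to the corresponding members of
$H$.
\end{lem}

\begin{proof}
The family over $\PP^s$ is a $\PP^1$-bundle having a section with
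normal bundle $\OO(-1)$.  So it is the blowing up of $\PP^{s+1}$ at a
point.  The map $u$ contracts the exceptional divisor and is not
constant.
\end{proof}

\begin{lem} \label{lem-nef}
The class $\psi$ is nonnegative on every complete curve in a fiber of
$\ev$.  If $X$ is $2$-Fano, then $\theta$ is nonnegative on every
complete curve in $\Mb$, and it is zero only if the corresponding maps
sweep out no surface.
\end{lem}

\begin{proof}
Consider the component of the total space containing $\sigma$.  If $u$
is constant on its general fiber, then $\psi$ is pulled back from a
cotangent class on some $\Mb_{0,r}$, and this is nef.  Otherwise
$u^*A$ is nef and nonzero on the component and $u^*A\cdot\sigma=0$.
Then $\sigma^2\leq 0$ by the Hodge index theorem.  The second
statement is the projection formula.
\end{proof}

\section{Computations on ruled surfaces} \label{sec-ruled}

\noindent
Let $\pi:S\rightarrow B$ be a morphism from a smooth projective
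surface to a smooth curve, with general fiber $\PP^1$.  Let $\sigma$
be a section, let $F$ be the class of a fiber, and put
$\psi=-\sigma^2$.  The fibers need not be reduced.  Every reducible
fiber contains a $(-1)$-curve disjoint from $\sigma$.  So $S$ is
obtained from a $\PP^1$-bundle by $r$ blowings up away from $\sigma$.
Denote by $E_1,\dots,E_r$ the total transforms of the exceptional
curves.  Each $F-E_i$ is effective, and numerically,
$$
\omega_\pi\equiv-2\sigma-\psi F+\textstyle\sum_iE_i.
$$
For a vector bundle $G$ on $S$ put $b(G)=c_1(G)\cdot\sum_iE_i$.  Since
$R\pi_*\OO(-\sigma)=0$, Grothendieck-Riemann-Roch gives,
\begin{equation} \label{eq-RR}
\deg R\pi_*G(-\sigma)=\ch_2(G)+\tfrac12(c_1(G)\cdot F)\psi-\tfrac12b(G).
\end{equation}
Suppose $G$ is trivial on a general fiber.  Then $\pi_*G(-\sigma)=0$,
and $R^1\pi_*G(-\sigma)$ has finite length $t(G)$.
Applying~\eqref{eq-RR} to $G$ and to $G^\vee$,
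\begin{equation} \label{eq-t}
\ch_2(G)=\tfrac12b(G)-t(G)=-\tfrac12b(G)-t(G^\vee).
\end{equation}

\begin{notat} \label{notat-delta}
Let $u:S\rightarrow X$ be a morphism whose restriction to a general
fiber is standard of degree $e$.  Put $b=b(u^*T_X)$, and write
$\ch_2\cdot S$ for the degree of $u^*\ch_2(T_X)$.  Denote by $\delta$
the degree of the subbundle of $\sigma^*u^*T_X$ that agrees with $T^+$
at a general point of $B$.
\end{notat}

\begin{prop} \label{prop-ruled}
\begin{enumerate}
\item[(i)] There is an inequality
$\ch_2\cdot S\leq\delta+\frac12e\psi-\frac12b$.
\item[(ii)] Assume $u$ contracts no $(-1)$-curve in a fiber, and
$\ch_2\cdot S>\delta+\frac12e\psi-1$.  Then $\pi$ is smooth, $u$ is
standard on every fiber, and $\ch_2\cdot S=\delta+\frac12e\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Pull back the Atiyah extension of $A$ to get an exact sequence,
$$
0\rightarrow\OO_S\rightarrow\mc{A}\rightarrow u^*T_X\rightarrow 0.
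$$
On a general fiber it does not split over $\OO(2)$, so $\mc{A}$
restricts to $\OO(1)^e\oplus\OO^q$.  Let $\mc{A}^+\subset\mc{A}$ be
the saturated subsheaf restricting to $\OO(1)^e$.  It is locally free,
and generically it is the preimage of $T^+$.  Hence
$c_1(\mc{A}^+)\cdot\sigma\leq\delta$, with equality if $\mc{A}^+$ is a
subbundle.  Let $Q=\mc{A}/\mc{A}^+$, and let $l$ be the length of
$Q^{\vee\vee}/Q$.  The bundle
$G=\mc{A}^+(-\sigma)\oplus Q^{\vee\vee}$ is trivial on a general
fiber, $b(G)=b$, and
\begin{equation} \label{eq-exact}
\ch_2\cdot S=c_1(\mc{A}^+)\cdot\sigma+\tfrac12e\psi+\ch_2(G)-l.
\end{equation}

\medskip\noindent
\textbf{(i):} By~\eqref{eq-t}, $\ch_2(G)\leq-b/2$.

\medskip\noindent
\textbf{(ii):} By~\eqref{eq-t}, $-2\ch_2(G)=t(G)+t(G^\vee)$.  So the
hypothesis forces $l=0$ and $t(G)+t(G^\vee)\leq 1$.  Suppose a fiber
$F$ is reducible, and let $C\subset F$ be a $(-1)$-curve disjoint from
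$\sigma$.  Since $u|_C$ is not constant, the Atiyah bundle
$\OO_C(1)^2$ of $u^*A|_C$ is a subsheaf of $\mc{A}|_C$.  Since $l=0$,
it follows that $h^0(G|_C(-1))\geq 2$.  The ideal of $F-C$ in $\OO_F$
is $\OO_C(-1)$.  Thus $h^0(G(-\sigma)|_F)\geq 2$.  The Euler
characteristic of this sheaf is $0$, so also
$h^1(G(-\sigma)|_F)\geq 2$.  This contradicts $t(G)\leq 1$.

\medskip\noindent
Therefore $\pi$ is smooth and $b=0$.  Then $t(G)=t(G^\vee)$
by~\eqref{eq-t}, so both vanish, and $G$ is trivial on every fiber.
Hence $\mc{A}$ restricts to $\OO(1)^e\oplus\OO^q$ on every fiber.  Its
quotient $u^*T_X$ has a summand of degree at least $2$, and it follows
that the fiber is standard.  The equality is~\eqref{eq-exact}.
\end{proof}

\section{Curves of nonnegative virtual canonical degree}
\label{sec-vir}

\noindent
The morphism $\ev:\Mb\rightarrow X$ carries a relative perfect
obstruction theory, \cite{BF}.  Denote by $\Kv$ the first Chern class
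of its determinant.  At a map from $\PP^1$, the obstruction space
vanishes iff the map is free.

\begin{lem} \label{lem-Kvir}
Let $B\rightarrow\Mb$ be a family over a smooth projective curve, with
smooth general fiber.  Let $S$ be the minimal resolution of its total
space.  In the notation of Section~\ref{sec-ruled},
$$
-\Kv\cdot B=\ch_2\cdot S+\tfrac12p\psi-\tfrac12b+2r.
$$
If $\ev$ is constant on $B$, then
$(u^*A)^2=(A\cdot\beta)^2\psi-\sum_i(u^*A\cdot E_i)^2$.
\end{lem}

\begin{proof}
The virtual tangent complex of $\ev$ has class,
$$
R\pi_*(u^*T_X(-\sigma))-R\pi_*R\mathit{Hom}(\Omega_\pi(\sigma),\OO).
$$
The degree of the first term is given by~\eqref{eq-RR}.  The boundary
divisor has degree $r$ on $B$, so the second term has degree $\psi-2r$
by \cite[Lemma 5.2]{dJS06}.  The last formula is a case of a relation
in~\cite{Pand} and~\cite[Section 6]{dJS06}.  It follows by squaring
$u^*A\equiv(A\cdot\beta)(\sigma+\psi F)-\sum_i(u^*A\cdot E_i)E_i$.
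\end{proof}

\begin{lem} \label{lem-cond}
Let $C$ be a point or a smooth curve mapping to $X$.  Let $V$ be an
irreducible component of $\Mb\times_XC$ containing a free map, and let
$\nu:\widetilde{V}\rightarrow V$ be its normalization.  Then,
$$
\nu^*\Kv=K_{\widetilde{V}/C}+\Delta,
$$
where $\Delta$ is effective and disjoint from the locus of free maps.
If $\dim V=1$, then $\Delta$ contains every point at which the
obstruction space of $\Mb\times_XC$ is nonzero.
\end{lem}

\begin{proof}
The two canonical sheaves are identified on the locus of free maps,
and $\Delta$ is the divisor of this identification.  It can be
computed \'etale locally.  There $\Mb\times_XC$, with its obstruction
theory, is the zero scheme of functions $s_1,\dots,s_c$ on a smooth
variety.  The ideal $I$ of $V$ has height $c$.  By prime avoidance,
adding suitable elements of $I^2$ makes $s_1,\dots,s_c$ a regular
sequence.  This does not change the differentials $ds_i$ along $V$.
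The new zero scheme $Z$ is a complete intersection, it is generically
reduced along $V$, and $\omega_Z|_V$ is the virtual canonical sheaf.
By duality,
$\omega_{\widetilde{V}}=\mathit{Hom}(\OO_{\widetilde{V}},\omega_Z)$.
So $\Delta$ is defined by the conductor, and is effective.  If the
conductor is the unit ideal at a point, then $Z=\widetilde{V}$ near
that point.  In dimension $1$ this means $Z$ is smooth, i.e., the
$ds_i$ are independent.
\end{proof}

\medskip\noindent
The next lemma is a variant of the theorem that relative anticanonical
divisors are not ample, \cite{KMM}, \cite[Section 5]{AD}.  The
difference is that the curve is required to be \emph{horizontal},
i.e., to dominate the base.

\begin{lem} \label{lem-hor}
Let $h:V\rightarrow\PP^1$ be a surjective morphism from a normal
projective variety.  Assume the general fiber is smooth (it may be
disconnected).  Let $\Delta$ be an effective $\QQ$-divisor supported
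in fibers such that $M=K_{V/\PP^1}+\Delta$ is $\QQ$-Cartier.  Then
$M\cdot\gamma\geq 0$ for some horizontal irreducible curve $\gamma$.
\end{lem}

\begin{proof}
Let $d$ be the relative dimension.  If $d=0$ then $M$ is effective, so
assume $d>0$.  Let $F$ be the class of a fiber and let $D$ be very
ample.  Let $t_0$ be the largest real number such that $N=D-t_0F$ is
nef.

\medskip\noindent
The first claim is that $N+M/(d+1)$ is nonnegative on every horizontal
curve $\gamma$.  Choose $v\in\gamma$ in a general fiber, and choose a
rational number $0<t<t_0$.  Then $D-tF$ is ample.  For $m$ large and
divisible, sections of $m(D-tF)$ generate all $m$-jets along the fiber
at $v$.  Choose $R=\binom{m+d}{d}$ sections giving a basis of these
jets.  The foliation $\mc{F}$ defined by $h$ is regular in codimension
$1$.  Form the Wronskian determinant of the chosen sections, using all
derivatives of order $\leq m$ along $\mc{F}$.  It does not vanish at
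$v$, and its divisor has class,
$$
Rm(D-tF)+\frac{Rm}{d+1}K_{\mc{F}}.
$$
Exterior product with $dh$ shows that $K_{V/\PP^1}-K_{\mc{F}}$ is
effective and supported in fibers.  So $D-tF+M/(d+1)$ is
$\QQ$-linearly equivalent to an effective divisor not containing
$\gamma$.  Letting $t$ tend to $t_0$ proves the claim.

\medskip\noindent
Now suppose $M$ is negative on every horizontal curve.  Since $N$ is
nef and not ample, it vanishes on an extremal ray of
$\overline{NE}(V)$.  Let $z$ span this ray.  Then $F\cdot z>0$.  Write
$z$ as a limit of effective cycles.  Because $N$ is nef and agrees
with $D$ on vertical curves, the vertical parts of these cycles tend
to $0$.  Therefore $M\cdot z\leq 0$, and
$$
(K_V+\Delta)\cdot z=M\cdot z-2F\cdot z<0.
$$
The non-lc locus of $(V,\Delta)$ lies in fibers, so $z$ is not in the
closed cone spanned by its curves.  By the cone and contraction
theorem for arbitrary effective boundaries, \cite[Theorem 1.1]{Fujino},
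a negative extremal ray with this property is spanned by a curve
$\gamma$.  This curve is horizontal and $N\cdot\gamma=0$.  The claim
gives $M\cdot\gamma\geq 0$, a contradiction.
\end{proof}

\begin{prop} \label{prop-surface}
Let $f:\PP^1\rightarrow X$ be a morphism.  Let $V$ be an irreducible
component of $\Mb\times_X\PP^1$ dominating $\PP^1$, whose general
fiber consists of standard maps.  There is a smooth projective curve
$B\rightarrow V$ dominating $\PP^1$ such that the associated surface
satisfies,
$$
2(p+1)\ch_2\cdot S\leq p\,\delta.
$$
\end{prop}

\begin{proof}
The coarse space of $\widetilde{V}$ is normal and projective.  Its
branch divisor lies in fibers, because standard maps have no
automorphisms.  So by Lemma~\ref{lem-cond}, $\Kv$ descends to a
divisor $M$ as in Lemma~\ref{lem-hor}.  Let $B$ be a cover of the
resulting curve $\gamma$ that maps to $V$.  By Lemma~\ref{lem-Kvir}
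and Proposition~\ref{prop-ruled}(i),
$$
\ch_2\cdot S\leq-\tfrac12p\psi+\tfrac12b-2r,\qquad
\ch_2\cdot S\leq\delta+\tfrac12e\psi-\tfrac12b.
$$
Adding $e$ times the first inequality to $p$ times the second
eliminates $\psi$,
$$
2(p+1)\ch_2\cdot S\leq p\,\delta+b-2er.
$$
Since $-K_X$ is ample and $F-E_i$ is effective, $b\leq er$.
\end{proof}

\section{Linear families} \label{sec-linear}

\begin{theorem} \label{thm-linear}
Let $X$ be a $2$-Fano manifold having a minimal family with
$(H,L)\cong(\PP^p,\OO(1))$, where $p\geq 0$.  Then $X\cong\PP^{p+1}$.
\end{theorem}

\begin{proof}
Put $m=p+1$.  By (F4), assume $m<n$.  The description of the leaves
below, and their transversality in Case 1, are essentially
in~\cite{Araujo} and~\cite{Hwang}.

\medskip\noindent
Applying Lemma~\ref{lem-cone} in families gives a dominant morphism
$g:\PP^m\times W\rightarrow X$, finite on each $\PP^m\times\{w\}$.
After cutting down $W$, assume it is smooth and $g$ is generically
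finite.  Lines in $\PP^m$ have anticanonical degree $m+1$ in $X$.  So
the ramification divisor has degree $0$ on $\PP^m$, and after
shrinking $W$ the map $g$ is \'etale.  Call the maps
$g_w:\PP^m\rightarrow X$ the \emph{leaves}.  They are unramified with
trivial normal bundle.  Every pointed line in a leaf is a standard
member of $U$, and its bundle $T^+$ is the tangent bundle of the leaf.
The lines through a point $y$ of a leaf form a connected component of
$\ev^{-1}(g_w(y))$.  As $U$ is irreducible, for general $x$ every
component of $U_x$ arises in this way.

\medskip\noindent
It suffices to find $f:\PP^1\rightarrow X$ and a component $V$ of
$\Mb\times_X\PP^1$ with the following properties.
\begin{enumerate}
\item[(a)] For general $t$, the fiber $V_t$ consists of the lines
through $f(t)$ in one or more leaves.  None of these leaves is tangent
to $f$ at $t$.
\item[(b)] Every curve $B\rightarrow V$ dominating $\PP^1$ has
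$\delta\leq 0$.
\end{enumerate}
Indeed, by (a) the surface $S$ of Proposition~\ref{prop-surface} has
$2$-dimensional image.  By (b), $\ch_2\cdot S\leq 0$.  This is a
contradiction.

\medskip\noindent
\textbf{Case 1: $U_x$ is disconnected for general $x$.}  Consider an
irreducible component $Z$ of
$(\PP^m\times W)\times_X(\PP^m\times W)$.  Let $Y$ be a component of a
general nonempty fiber of $Z\rightarrow W\times W$.  It is smooth and
complete, and its tangent space is the intersection of the tangent
spaces of the two leaves.  The fiber $Z_w$ over the first factor $W$
is \'etale over $\PP^m$, and $Y$ is a component of a general fiber of
$Z_w\rightarrow W$.  So the normal bundle of $Y$ in $Z_w$ is trivial.
It is also a quotient of the ample bundle $T_{\PP^m}|_Y$.  Therefore
$\dim Y$ is $0$ or $m$.  If it is $m$, then $Y$ is the graph of an
automorphism of $\PP^m$ identifying the two leaves.  Thus distinct
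components of $U_x$ give leaves whose tangent spaces at $x$ intersect
in $0$.

\medskip\noindent
Let $f$ be a general line in a general leaf.  Let $V$ correspond to
another component of $U_{f(t)}$.  Then (a) holds.  The bundle defining
$\delta$ is a subsheaf of the pullback of the normal bundle of the
leaf containing $f$.  This normal bundle is trivial, so (b) holds.

\medskip\noindent
\textbf{Case 2: $U_x$ is connected for general $x$.}  Since $X$ is
normal, every fiber of $U\rightarrow X$ is connected.  So for every
$x$ in the image $X^\circ$ of $g$, the image of any leaf through $x$
is the union of the curves in $U_x$.  After shrinking $W$, this gives
a smooth morphism $\varphi:X^\circ\rightarrow W^\circ$ whose fibers
are the images of the leaves.

\medskip\noindent
Consider the irreducible components of $\operatorname{Hom}(\PP^1,X)$
whose general member meets $X^\circ$ and is not contracted by
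$\varphi$, and whose members dominate $W^\circ$.  These exist because
$X$ is rationally connected, \cite{KMM}.  Choose one of least
$A$-degree, and let $f$ be a very general member.  Let $V$ be the
closure of the part of $U\times_X\PP^1$ over $X^\circ$.  Then (a)
holds.  Let $\mc{F}\subset f^*T_X$ be the subbundle generically equal
to $\ker d\varphi$.  Property (b) says that $\deg\mc{F}\leq 0$.

\medskip\noindent
This is a standard use of bend-and-break.  By dominance,
$\mc{N}=f^*T_X/\mc{F}$ is globally generated.  On an open subset of
the chosen component, $f\mapsto\varphi\circ f$ is a morphism whose
differential factors through $H^0(\mc{N})$.  So its image has
dimension at most $\chi(\mc{N})$.  Its fiber through $f$ therefore has
dimension at least,
$$
\chi(f^*T_X)-\chi(\mc{N})=\deg\mc{F}+m.
$$
Suppose $\deg\mc{F}>0$.  Then $f$ moves in a $1$-parameter family
keeping fixed both $\varphi\circ f$ and the image of one general
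point.  By~\cite[Proposition 3.1]{Debarre}, some limit
$f_0:\PP^1\rightarrow X$ has smaller degree.  The fibers of $\varphi$
are complete, so $\varphi\circ f_0=\varphi\circ f$.  This curve
contains a very general point of $W^\circ$.  Hence $f_0$ belongs to
one of the components considered, contradicting minimality.
\end{proof}

\section{Cubic and Veronese families} \label{sec-ver}

\noindent
In this section $X$ is $2$-Fano, and $U$ is a minimal family with
$(H,L)$ equal to $(\PP^1,\OO(3))$ or to $(\PP^p,\OO(2))$, $p\geq 1$.
In each case a threefold is swept out by curves meeting one general
member of $U$.  The point is to show that none of these curves breaks
or is obstructed.

\begin{notat} \label{notat-V}
Let $f:\PP^1\rightarrow X$ be a general member of $U$.  Let $s$ be the
section $t\mapsto(f,t)$ of $\Mb\times_X\PP^1$.  This stack is smooth
over $\PP^1$ along $s$.  Denote by $V$ its irreducible component
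containing $s$.  The general fiber of $V$ is $H$.  Because the maps in
$s$ do not move, $\psi\cdot s=-2$ and $\theta\cdot s=0$.  The normal
bundle of $s$ in $V$ is $\OO(-1)^p$.
\end{notat}

\subsection{The cubic case}

\begin{prop} \label{prop-cubic}
If $(H,L)\cong(\PP^1,\OO(3))$, then $\ch_3(T_X)$ is negative on some
threefold in $X$.
\end{prop}

\begin{proof}
Put $a=A\cdot\beta$.  By Lemmas~\ref{lem-ch} and~\ref{lem-Kvir}, the
degrees of $\psi$, $\theta$ and $\TT(A^2)$ on a fiber of $V$ are $3$,
$1/2$ and $3a^2$.  Fix any $t\in\PP^1$, and let $\gamma$ be the
component of $V_t$ through $s(t)$.  It has multiplicity $1$, and its
general member has no automorphisms.  So $2\theta\cdot\gamma$ is a
positive integer.  By Lemma~\ref{lem-nef}, $\theta\cdot\gamma=1/2$ and
the other components sweep out no surface.  Hence
$\TT(A^2)\cdot\gamma=3a^2$.  Also $\psi\cdot\gamma\leq 3$.  Apply the
last formula of Lemma~\ref{lem-Kvir} to a cover of $\gamma$.  It shows
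that $\psi\cdot\gamma=3$ and every $u^*A\cdot E_i$ is $0$.  By
stability, every member of $\gamma$ has irreducible domain.

\medskip\noindent
Lemma~\ref{lem-Kvir} now gives $\Kv\cdot\gamma=-2$.  The normalization
of $\gamma$ is a smooth orbifold curve.  Its canonical degree is at
least $-2$, with equality only for $\PP^1$.  By Lemma~\ref{lem-cond},
equality holds and every member of $\gamma$ is free.  So
$\gamma\cong\PP^1$ is a connected component of a fiber of $\ev$, and
$\ev$ is smooth along it.  Since $V_t$ is connected, $V$ is a
$\PP^1$-bundle.

\medskip\noindent
Let $F$ be the class of a fiber of $V$.  Then $s^2=-1$, $\psi=3s+F$
and $2\theta=s+F$.  Thus $\psi^2=-3$ and $\theta\psi=1/2$.  Also
$\ch_2(T_{V/\PP^1})=0$.  By Lemma~\ref{lem-ch},
$$
\TT(\ch_3(T_X))\cdot V=\ch_2(T_{V/\PP^1})-\tfrac12\theta\psi
+\tfrac14\psi^2=-1.
$$
\end{proof}

\subsection{The Veronese case}

\noindent
Assume $H=\PP(\Lambda)$ and $L=\OO(2)$, where $\dim\Lambda=p+1$.  The
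map $\tau$ is induced by a linear map
$\varpi:\Sym^2\Lambda\rightarrow T_xX$.  It need not be injective, but
the following is enough.

\begin{lem} \label{lem-secant}
For a general $2$-dimensional subspace $\Lambda'\subset\Lambda$, the
map $\varpi$ is injective on $\Lambda'\cdot\Lambda$.
\end{lem}

\begin{proof}
For general $v_1,v_2$, the affine tangent spaces $\varpi(v_1\Lambda)$
and $\varpi(v_2\Lambda)$ have dimension $p+1$.  Let $d\geq 1$ be the
dimension of their intersection.  The claim is that $d=1$.  Because
$\tau$ is birational, its image has degree $2^p$ and is not linear.
So $d\leq p$.

\medskip\noindent
Let $\mc{K}$ be the universal curve over the open subset of $U$ of
free, birational maps.  The morphism $u:\mc{K}\rightarrow X$ is
smooth.  The smooth variety $\mc{K}\times_X\mc{K}$ parametrizes chains
of two curves, one from $x$ to $y$ and one from $z$ to $y$.  Take the
component on which the two curves generically lie in the same
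component of $U_y$.  Let $Y$ be a component of a general fiber of the
map $(x,z)$ to $X\times X$.  It is smooth, and it has dimension $d$ by
(F3).  It is complete, because each of $x$ and $z$ is a general point
of $X$.

\medskip\noindent
For fixed $x$, the point $z$ moves in dimension $2p+2-d>p+1$.  So no
member of $U_x$ contains $z$.  Thus $y\neq x$ and $y\neq z$ everywhere
on $Y$.  By~\eqref{eq-dec}, $y^*A\equiv(A\cdot\beta)L$ for each of the
two projections from $Y$ to $\PP^p$.  Therefore the two hyperplane
classes have the same pullback $h$, numerically.  The class $h$ is
ample: the two curves are distinct, so they determine $y$ up to
finitely many choices.

\medskip\noindent
On $Y$, the tangent bundle of each factor $\mc{K}$ has Chern character
$(p+1)\exp(h)+\exp(2h)$, up to a constant.  By~\eqref{eq-dec} and
Lemma~\ref{lem-ch},
$$
y^*\ch(T_X)=n+(1-\exp(-2h))\bigl((p+1)\exp(h)+\exp(2h)\bigr).
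$$
The normal bundle of $Y$ in $\mc{K}\times_X\mc{K}$ is trivial.
Therefore, up to a constant,
$$
\ch(T_Y)\equiv(p+1)(\exp(h)+\exp(-h))+\exp(2h).
$$
So $c_1(T_Y)\equiv 2h$ and $\ch_2(T_Y)\equiv(p+3)h^2$.  In particular
$Y$ is $2$-Fano.

\medskip\noindent
Take a minimal family on $Y$, say of $h$-degree $c$, with associated
pair $(H',L')$.  Then $\dim H'=2c-2$, and by Lemma~\ref{lem-ch},
$$
-K_{H'}\equiv\bigl((p+3)c^2+c-1\bigr)L'.
$$
If $c\geq 2$ the coefficient exceeds $\dim H'+1$, contradicting (F4)
for $H'$.  So $c=1$ and $H'$ is a point.  By Theorem~\ref{thm-linear},
$Y\cong\PP^1$.
\end{proof}

\medskip\noindent
Return to Notation~\ref{notat-V}.  The generic fiber of $V$ has a
rational point, so it is a projective space.  Put
$\mc{V}=\OO(1)\oplus\OO^p$, and identify the subbundle
$\OO(1)\cdot\mc{V}$ of $\Sym^2\mc{V}$ with $T^+\subset f^*T_X$.
By (F3), the generic fiber of $V$ can be identified with that of
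$P=\PP(\mc{V})$ so that $s=\PP(\OO(1))$, and so that the tangent map
is induced by a rational homomorphism,
$$
\varpi:\Sym^2\mc{V}\dashrightarrow f^*T_X,
$$
which is the identity on $T^+$.  For general $v\in\CC^p$, put
$\mc{V}'=\OO(1)\oplus\OO v$ and $P'=\PP(\mc{V}')$.  The next proof
uses Mok's observation that the second fundamental form is constant
along a standard curve, \cite{Mok}.

\begin{lem} \label{lem-reg}
The homomorphism $\varpi$ is regular on $\PP^1$.  It is injective on
every fiber of $\mc{V}'\cdot\mc{V}$.
\end{lem}

\begin{proof}
By (F3), the tangent map $V\dashrightarrow\PP(f^*T_X)$ is an immersion
along $s$.  Its fiberwise second fundamental form along $s$ is a
homomorphism,
$$
F_2:\Sym^2(\OO(-1)^p)\rightarrow\OO(-2)^q.
$$
So $F_2$ is a constant symmetric bilinear map on $\CC^p$ with values
in $\CC^q$.  Apply Lemma~\ref{lem-secant} at a general point of
$\PP^1$.  It shows that $F_2(v,\cdot)$ is injective for general $v$.

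\medskip\noindent
Fix $t\in\PP^1$ and a generator $v_0$ of $\OO(1)$ near $t$.  Use
affine coordinates $(1,x,w)$ corresponding to the three summands of
$f^*T_X$.  The image of the germ of $V$ at $s(t)$ is a graph,
$$
w=F_2(x,x)+F_3(x,x,x)+F_4(x,x,x,x)+\cdots,
$$
where the symmetric multilinear maps $F_j$ are regular at $t$.  Write
$\varpi(v^2)=(a_0,a_1,a_2)$.  The curve
$\epsilon\mapsto\varpi((v_0+\epsilon v)^2)$ lies on this graph, and it
has coordinates,
$$
x=\frac{2\epsilon v+\epsilon^2a_1}{1+\epsilon^2a_0},\qquad
w=\frac{\epsilon^2a_2}{1+\epsilon^2a_0}.
$$
Multiply the equation of the graph by $(1+\epsilon^2a_0)^2$, and
compare coefficients of $\epsilon^2$, $\epsilon^3$ and $\epsilon^4$.
This gives,
\begin{gather*}
a_2=4F_2(v,v),\qquad F_2(v,a_1)=-2F_3(v,v,v),\\
a_0a_2=F_2(a_1,a_1)+12F_3(v,v,a_1)+16F_4(v,v,v,v).
\end{gather*}
Since $F_2(v,\cdot)$ is injective, $a_2$ is a nonzero constant, then
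$a_1$ is regular, and then $a_0$ is regular.  Squares of general
vectors span $\Sym^2\CC^p$, so $\varpi$ is regular.  It is the
identity on $T^+$, and it induces a nonzero multiple of
$F_2(v,\cdot)$ on $\mc{V}'\cdot\mc{V}/T^+$.  This proves the second
statement.
\end{proof}

\begin{prop} \label{prop-ver}
If $(H,L)\cong(\PP^p,\OO(2))$ with $p\geq 1$, then $\ch_3(T_X)$ is
negative on some threefold in $X$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-reg}, the map $P\dashrightarrow\PP(f^*T_X)$ is
regular and immersive along $P'$.  It embeds $P'$ as a family of
smooth conics.  The germs of $P$ and $V$ along $s$ have the same
image, so $P\dashrightarrow V$ is an isomorphism near $s$.  Let
$V'\subset V$ be the strict transform of $P'$.  On its fibers $\psi$
has degree $2$, and $\theta$ has degree $1$ by Lemma~\ref{lem-ch}.

\medskip\noindent
Fix any $t\in\PP^1$.  Let $\gamma$ be the component of $V'_t$ through
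$s(t)$; it is birational to the line $P'_t$.  By Lemma~\ref{lem-nef},
$\psi\cdot\gamma\leq 2$.  The derivative of $u$ at the marked point
maps $\sigma^*\omega_\pi^\vee$ to the tautological bundle of the
conic, which has degree $-2$.  Therefore $\psi\cdot\gamma=2$, and this
derivative vanishes nowhere on $\gamma$.

\medskip\noindent
The generic member of $\gamma$ has no automorphisms, so it is defined
over the function field of $P'_t$.  Let $S_0$ be the normalization of
its closure in $P'_t\times X$.  Over a Galois cover of $P'_t$ there is
a family of stable maps.  Near each point of its marked section, some
local function on $X$ is a coordinate on the fibers.  This function is
Galois invariant.  So the quotient $S_0$ is smooth over $P'_t$ along
$\sigma$, and $\sigma^2=-2$.  Let $S$ be the minimal resolution of
$S_0$.  The map $u$ contracts no $(-1)$-curve in a fiber of $S$.

\medskip\noindent
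By (F3) and Lemma~\ref{lem-reg}, the bundle defining $\delta$ is
$\varpi(\OO_{P'_t}(-1)\cdot\mc{V}_t)\cong\OO(-1)^{p+1}$.  Hence,
$$
\delta+\tfrac12e\psi=-(p+1)+(p+2)=1.
$$
Since $\ch_2\cdot S>0$, Proposition~\ref{prop-ruled}(ii) applies.  So
every member of $\gamma$ is standard, and $\theta\cdot\gamma=1$.  By
Lemma~\ref{lem-nef}, no other component of $V'_t$ sweeps out a
surface.  But a curve in a fiber of $\ev$ containing a standard map
does sweep out a surface.  As $V'_t$ is connected, it equals $\gamma$.
Thus $V'$ consists of standard maps.  The tangent map
$V'\rightarrow P'$ is finite and birational, hence an isomorphism.

\medskip\noindent
It remains to compute on the $\PP^1$-bundle over $P'$.  Let $F$ be the
class of a fiber of $P'$, and let $\OO(-\xi)\subset\mc{V}'$ be the
tautological subbundle.  Then $\xi F=1$, $\xi^2=-1$ and $\psi=2\xi$.
Define $\mc{A}^+\subset\mc{A}$ as in Proposition~\ref{prop-ruled}.
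Both $\mc{A}^+(-\sigma)$ and $\mc{A}/\mc{A}^+$ are pulled back from
$P'$.  Also $\sigma^*\mc{A}^+$ is an extension of $\mc{V}(-\xi)$ by
$\OO$.  Since $\pi_*\exp(\sigma)=(1-\exp(-\psi))/\psi$,
$$
\TT(\ch(T_X))=\ch(\sigma^*\mc{A}^+)\frac{\exp(\psi)-1}{\psi}
=\bigl(1+(p+1+F)\exp(-\xi)\bigr)\bigl(1+\xi+\tfrac23\xi^2\bigr).
$$
The term of degree $2$ is $(p+5)\xi^2/6$.  So
$\TT(\ch_3(T_X))\cdot P'=-(p+5)/6$.
\end{proof}

\section{Iterated minimal families} \label{sec-main}

\begin{hyp} \label{hyp-chain}
The manifold $H_0=X$ is $k$-Fano, and $j\geq 1$.  For $1\leq i\leq j$,
the manifold $H_{i-1}$ is Fano, and $(H_i,L_i)$ is the pair associated
to a minimal family on it.  For $1\leq i<j$, the family chosen on
$H_i$ has $L_i$-degree $1$.  Denote by $d_i$ the dimension of $H_i$.
\end{hyp}

\begin{lem} \label{lem-iter}
Assume Hypothesis~\ref{hyp-chain}.  Let $Z\subset H_j$ be a subvariety
of dimension $s\geq 1$ with $j+s\leq k$.  Put,
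$$
c=\frac{-K_{H_j}\cdot L_j^{s-1}\cdot Z}{L_j^s\cdot Z},\qquad
D=(j+1)c-jd_j,\qquad D'=j(d_j+2)-(j-1)d_{j-1}.
$$
\begin{enumerate}
\item[(i)] $D>0$.
\item[(ii)] If $j\geq 2$, then $0<(j-1)D'<jD$.
\item[(iii)] If $s=2$, then
$2\ch_2(T_{H_j})\cdot Z>\frac{j}{j+2}(c-2)L_j^2\cdot Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Z_j=Z$ and $Z_{i-1}=u_*\pi^*Z_i$.  Then $Z_i$ is a nonzero
effective cycle on $H_i$ of dimension $m_i=s+j-i$.  By~\eqref{eq-dec},
for $1\leq i<j$,
$$
\TT(L_i)=1,\qquad\TT(\alpha L_i)=\TT(\alpha)L_{i+1}
\quad\text{for $\alpha$ of positive degree}.
$$
In particular, $N=L_i^{m_i}\cdot Z_i$ is independent of $i\geq 1$.
Define polynomials,
\begin{align*}
f_i(t)&=\frac1N\sum_{r=0}^{m_i}
\bigl(\ch_r(T_{H_i})L_i^{m_i-r}\cdot Z_i\bigr)t^r\qquad(i\geq 1),\\
f_0(t)&=\frac1N\sum_{r=1}^{m_0}
\bigl(\TT(\ch_r(T_X))L_1^{m_0-r}\cdot Z_1\bigr)t^r.
\end{align*}
Because $L_1$ is ample and $m_0\leq k$, the displayed coefficients of
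$f_0$ are positive.  Put $\Phi(f)=(f(t)-f(0))/(1-\exp(-t))$.  By
Lemma~\ref{lem-ch},
$$
f_{i+1}\equiv\Phi(f_i)-1-\exp(t)\pmod{t^{m_i}}.
$$
Since $\Phi$ kills $1$ and fixes $\exp(t)$, for $i\geq 1$,
$$
f_i\equiv\Phi^i(f_0)-1-i\exp(t)\pmod{t^{m_i+1}}.
$$

\medskip\noindent
Modulo $t^{m_0+1}$, write $f_0=\sum_{a=0}^{m_0}\mu_a\exp(at)$.  For a
polynomial $P$ put $\lambda(P)=\sum_a\mu_aP(a)$.  Then
$\lambda(a^r)>0$ for $1\leq r\leq m_0$.  So $\lambda$ is positive on
every nonzero polynomial of degree $\leq m_0$ having nonnegative
coefficients and no constant term.  Put
$P_i(a)=a(a+1)\cdots(a+i-1)/i!$.  Iterating
$\Phi(\exp(at))=\exp(t)+\dots+\exp(at)$ gives,
$$
\Phi^i(\exp(at))=P_i(a)+P_{i+1}(a)\,t
+\frac{2a+i}{i+2}P_{i+1}(a)\frac{t^2}{2}+\cdots.
$$
Comparing coefficients, $\lambda(P_i)=d_i+i+1$ for $1\leq i\leq j$,
and $\lambda(P_{j+1})=c+j$.

\medskip\noindent
\textbf{(i) and (ii):} The identity $aP_i=(i+1)P_{i+1}-iP_i$ gives
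$D=\lambda(aP_j)$.  For $j\geq 2$ it also gives,
$$
D'=\lambda(aP_{j-1}),\qquad jD-(j-1)D'=\lambda(a^2P_{j-1}).
$$

\medskip\noindent
\textbf{(iii):} The coefficient of $t^2$ in $f_j$ gives,
$$
\frac{2\ch_2(T_{H_j})\cdot Z}{N}+j
=\lambda\Bigl(\frac{2a+j}{j+2}P_{j+1}\Bigr)>\frac{j}{j+2}(c+j).
$$
\end{proof}

\medskip\noindent
Two classification results of Araujo and Castravet are used to exclude
two cases of small dimension.
\begin{enumerate}
\item[(C1)] Let $(H,L)$ come from a minimal family on a $2$-Fano
manifold, with $\dim H>0$.  Then $L$ generates $\operatorname{Pic}(H)$,
or $H$ is a projective space, or $H$ belongs to one of five explicit
series.  Every member of these series is a projective bundle of Picard
number $2$.  See \cite[Theorem 1.4(2)]{AC12} and
\cite[Section 2]{HFM}.
\item[(C2)] Let $Y$ be a Fano manifold of index $3$ and dimension $4$
or $5$.  If $\ch_2(T_Y)$ is positive on
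$\overline{NE}_2(Y)\setminus\{0\}$, then $Y$ is the fivefold
$G_2/P_2$, \cite[Theorem 1.3]{AC13}.  Its lines through a point form a
twisted cubic, i.e., $(H,L)\cong(\PP^1,\OO(3))$.
\end{enumerate}

\begin{prop} \label{prop-chain}
Assume Hypothesis~\ref{hyp-chain}, with $k\geq 3$ and $j\leq k-1$.
Assume $X$ is not a projective space.
\begin{enumerate}
\item[(i)] The manifold $H_j$ is Fano of positive dimension, and it is
not a projective space.
\item[(ii)] Every minimal family on $H_j$ has $L_j$-degree $1$.
\item[(iii)] If $j\leq k-2$, then $H_j$ is $2$-Fano.
\end{enumerate}
\end{prop}

\begin{proof}
By induction on $j$, $H_{j-1}$ is $2$-Fano and is not a projective
space.

\medskip\noindent
\textbf{(i):} By Theorem~\ref{thm-linear}, $d_j>0$.  By
Lemma~\ref{lem-iter}(i), every curve $C\subset H_j$ satisfies,
\begin{equation} \label{eq-index}
-K_{H_j}\cdot C>\frac{j}{j+1}d_j\,L_j\cdot C.
\end{equation}
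So $H_j$ is Fano.  Suppose $(H_j,L_j)\cong(\PP^d,\OO(a))$.  Then
$c=(d+1)/a$, and $a\geq 2$ by Theorem~\ref{thm-linear}.  If $j=1$,
then~\eqref{eq-index} gives $a=2$ or $(d,a)=(1,3)$.  Since $X$ is
$3$-Fano, this contradicts Proposition~\ref{prop-ver} or
Proposition~\ref{prop-cubic}.

\medskip\noindent
Let $j\geq 2$.  As $D'$ is a positive integer,
Lemma~\ref{lem-iter}(ii) gives,
$$
1\leq\frac{2(j-1)}{j}<2D\leq(j+1)-(j-1)d.
$$
Thus $d=1$.  Then $D=2(j+1)/a-j$ is positive only for $a=2$, in which
case $D=1$.  Lemma~\ref{lem-iter}(ii) now forces $D'=1$, i.e.,
$(j-1)d_{j-1}=3j-1$.  So $(j,d_{j-1})$ is $(2,5)$ or $(3,4)$.

\medskip\noindent
A projective bundle of Picard number $2$ is not $2$-Fano, by
Theorem~\ref{thm-linear} applied to the lines in its fibers.  So by
(C1), $L_{j-1}$ generates $\operatorname{Pic}(H_{j-1})$.  The chosen
family has $L_{j-1}$-degree $1$ and anticanonical degree $3$, so
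$H_{j-1}$ has index $3$.  By Lemma~\ref{lem-iter}(iii) for $j-1$, the
class $6\ch_2(T_{H_{j-1}})-L_{j-1}^2$ is positive on every surface.
Hence (C2) applies and gives $a=3$, a contradiction.

\medskip\noindent
\textbf{(ii):} By (i) and (F4), a member $C$ of a minimal family has
$-K_{H_j}\cdot C\leq d_j$.  By~\eqref{eq-index}, $L_j\cdot C=1$.

\medskip\noindent
\textbf{(iii):} By (i), $d_j\geq 2$.  Let $C$ be a rational curve of
least degree in an extremal ray of $H_j$.  Its anticanonical degree is
at most $d_j+1$.  In case of equality its deformations would cover
$H_j$, \cite[IV.2.6]{Kollar}, and give a minimal family contradicting
(F4).  So~\eqref{eq-index} gives $L_j\cdot C=1$ and
$-K_{H_j}\cdot C\geq 2$.  By the cone theorem, $-K_{H_j}-2L_j$ is nef.
Thus $c\geq 2$ for every surface, and Lemma~\ref{lem-iter}(iii)
finishes the proof.
\end{proof}

\begin{theorem} \label{thm-main}
Let $X$ be a $k$-Fano manifold of dimension $n\geq k$.  A general
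point $x\in X$ is contained in a rational subvariety of dimension $k$.
If $k\geq 3$, then for every minimal family $U$ there is a finite
morphism $g:\PP^k\rightarrow X$, birational onto its image, sending a
point $o$ to $x$ and the lines through $o$ to members of $U_x$.
\end{theorem}

\begin{proof}
For $k=1$ this is Mori's theorem.  For projective space it is clear,
so assume $X$ is not a projective space.  Let $k=2$.  By
Theorem~\ref{thm-linear} and Lemma~\ref{lem-iter}(i), $H_1$ is Fano of
positive dimension.  A rational curve in $H_1$ sweeps out a
unirational surface through $x$.  This surface is rational by
Castelnuovo's theorem.

\medskip\noindent
Let $k\geq 3$.  By Proposition~\ref{prop-chain}, the family $U$
extends to a sequence $H_1,\dots,H_{k-1}$ satisfying
Hypothesis~\ref{hyp-chain}.  Moreover there is a map
$\PP^1\rightarrow H_{k-1}$ of $L_{k-1}$-degree $1$.  Apply
Lemma~\ref{lem-cone} repeatedly.  For each $i\geq 1$ this gives a
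morphism $\PP^{k-i}\rightarrow H_i$ pulling back $L_i$ to $\OO(1)$.
The last step gives $g:\PP^k\rightarrow X$.

\medskip\noindent
It remains to prove $g$ is birational.  Let $h\in H_1$ be the general
point used to define $H_2$.  The image of $\PP^{k-1}$ lies in the
union of the members through $h$ of the family chosen on $H_1$.  This
union avoids any point $z\in H_1$ fixed in advance.  Otherwise, the
free members through $z$ would dominate $H_1$.  But they sweep out a
locus of dimension at most $d_2+1$, and $d_2+1<d_1$ by (F4).

\medskip\noindent
Therefore, by (F2), no curve parametrized by $\PP^{k-1}$ is singular
at $x$.  Thus $o$ is the only point of $g^{-1}(x)$, and $dg$ is
nonzero on the tangent direction of every line through $o$.  So the
scheme $g^{-1}(x)$ is a reduced point.  A finite morphism with such a
fiber is a closed immersion over a neighborhood of $x$.
\end{proof}

\begin{rmk}
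The second statement fails for $k=2$.  The quadric threefold is
$2$-Fano and contains no plane.  For this variety the threefold of
Proposition~\ref{prop-ver} is $X$ itself, and $\ch_3(T_X)$ has degree
$-1$, as computed there.
\end{rmk}

\end{document}
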